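\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ES}{\mathbb E_{\mathcal S}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ii}{\mathrm i}
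\newcommand{\MI}{\mathsf I}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Universality of Mutual Information with\\ Deterministic Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When a signal with i.i.d.\ entries is observed through a large matrix $A$ in Gaussian noise, the replica method predicts the mutual information from the spectrum of $A^*A$. The prediction and its known proofs rely on averaging over a random $A$. It has been asked whether the same formula holds for the deterministic matrices on which approximate message passing is known to be universal. We prove that it does for complex channels. The result covers every signal-to-noise ratio and every bounded spectrum, including the regime of first-order phase transitions, where message passing fails to reach the optimal error. The signal may have any circularly symmetric law of finite variance, or any law of finite variance if its entries are scrambled by known random phases. Equiangular tight frames and the spikes-and-sines matrix are examples. The proof takes the Hermite expansion of divergence-free functions, used by Dudeja, Lu and Sen to study message passing, and applies it to the posterior mean itself.
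\end{abstract}

\tableofcontents

\section{Introduction}

Linear estimation is the problem of recovering a vector $x$ with $N$ i.i.d.\ entries from
\begin{equation}\label{eq:model0}
y=Ax+w,
\end{equation}
where $A$ is known and $w$ is Gaussian noise. It is a basic model for compressed sensing, multiuser communication and Bayesian regression. The mutual information between $x$ and $y$ is the rate that this input law can carry, and its derivatives are the smallest achievable mean squared errors.

The replica method gives a scalar formula for the limit of the mutual information when $A$ has i.i.d.\ entries \cite{Tanaka} or Haar distributed singular vectors \cite{TUK,TCVS}. The formula sees $A$ only through the spectrum of $A^*A$. In applications, however, $A$ is often a fast transform or an algebraic construction, and there is no ensemble to average over.

For iterative algorithms this gap has been closed. Dudeja, Lu and Sen \cite{DLS} showed that approximate message passing (AMP) cannot tell a Haar ensemble from a deterministic delocalized matrix with random signs, and \cite{DSL,WZF} extended this to general first-order methods. Li, Fan, Sen and Wu \cite{LFSW} then posed the open question of whether the mutual information and the Bayes risk are universal as well. The results on algorithms do not settle it. When the replica equations have several solutions, AMP can stop at one of them while the formula selects another. The Bayes estimator is then not close to any known iteration, and it could conceivably exploit, or suffer from, the arithmetic structure of $A$.

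In this paper we answer the question for complex channels, with no restriction on the number of solutions.

\subsection{Notation}

\emph{Constants:} $K$ is a finite constant that does not depend on $N$ and may change from line to line.

\emph{Linear algebra:} $\|\cdot\|$ is the Euclidean or operator norm. Inequalities between Hermitian matrices refer to the positive semidefinite order, and scalars stand for multiples of the identity. We write $Z=Z_+-Z_-$ for the splitting of a Hermitian $Z$ into positive and negative parts.

\emph{Probability:} $\MI(\cdot\,;\cdot)$ is mutual information in nats. A standard complex Gaussian $z$ has $\E|z|^2=1$. A law on $\C$ is circularly symmetric if it is invariant under rotations.

\subsection{Main Result}

\begin{definition}[Delocalized Design]\label{def:design}
A sequence of deterministic complex matrices $A$ with $N$ columns is a delocalized design with spectrum $\mu$ if $Q=A^*A$ satisfies:
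\begin{enumerate}
\item $\sup_N\|Q\|<\infty$, and the empirical eigenvalue distribution of $Q$ converges weakly to $\mu$.
\item For each fixed $k\ge1$, the matrix $B=Q^k-N^{-1}\Tr Q^k$ has $\sum_{i,j}|B_{ij}|^4=o(N)$.
\end{enumerate}
\end{definition}

\begin{remark}
The second condition holds as soon as $\max_{i,j}|B_{ij}|\to0$, at any rate. The universality class of \cite{DSL} asks for the rate $N^{-1/2+o(1)}$.
\end{remark}

\begin{assumption}[Signal and Noise]\label{as:model}
The entries of $x$ are i.i.d.\ with a law $P$ on $\C$ of finite variance. The noise $w$ is standard complex Gaussian. The diagonal matrix $D$ has i.i.d.\ entries uniform on the unit circle. The three are independent.
\end{assumption}

\paragraph{The Replica Formula.} Let $\psi_P(r)=\MI(x_1;\sqrt r\,x_1+w_1)$. Its derivative $m_P(r)$ is the minimum mean squared error of this scalar channel. For $\gamma>0$ put
\begin{gather}
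g(\gamma)=\int\frac{\mu(d\lambda)}{\lambda+\gamma},\qquad r(\gamma)=\frac1{g(\gamma)}-\gamma,\qquad L(\gamma)=\int\log(\lambda+\gamma)\,\mu(d\lambda),\nonumber\\
V(\gamma)=\psi_P(r(\gamma))+L(\gamma)+\log g(\gamma).\label{eq:V}
\end{gather}
Note that $0\le r(\gamma)\le\int\lambda\,d\mu$.

\begin{theorem}\label{thm:main}
Let $A$ be a delocalized design with spectrum $\mu$. Under Assumption~\ref{as:model},
\[
\lim_{N\to\infty}\frac1N\,\MI(x;ADx+w\mid D)=\inf_{\gamma>0}V(\gamma).
\]
In particular, if $P$ is circularly symmetric, then $N^{-1}\MI(x;Ax+w)$ has the same limit.
\end{theorem}

\begin{remark}\label{rem:crit}
Suppose that neither $P$ nor $\mu$ is a point mass. Then $r'>0$ and $V'=r'\cdot(m_P(r)-g)$. The derivative is negative for $\gamma<1/\Var(P)$ and positive for $\gamma>1/m_P(\int\lambda\,d\mu)$, so the infimum is attained at a critical point. In terms of $e=g(\gamma)$ and the R-transform $\mathcal R$ of $\mu$, the critical points solve
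\[
e=m_P(r),\qquad r=\mathcal R(-e),
\]
and $V=\psi_P(r)+\int_0^e\mathcal R(-z)\,dz-re$. This is the prediction of \cite{TUK,TCVS}, together with its rule for choosing among several solutions.
\end{remark}

\begin{remark}[Scope]
The matrix $A$ and the law $P$ may be real. The proof does, however, use the continuous symmetry supplied by $D$ or by a circularly symmetric $P$. The purely real model, with signs in place of phases, is the one treated in \cite{LFSW}, and it is not covered here. The proof also gives no rate of convergence.
\end{remark}

\subsection{Examples of Delocalized Designs}

\paragraph{Example 1 (Tight Frames).} Suppose that $A$ has $(\delta+o(1))N$ rows, $AA^*=t$, the columns have equal norms, and their largest pairwise inner product tends to zero. Then $Q^k=t^{k-1}Q$, so $A$ is a delocalized design, and $\mu$ puts mass $\delta$ at $t$ and $1-\delta$ at $0$. This includes equiangular tight frames, unions of a fixed number of mutually unbiased bases such as spikes and sines, and the rows of a Fourier matrix of prime order indexed by the quadratic residues.

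\paragraph{Example 2 (Any Spectrum).} Let $N$ be prime and let $\phi\ge0$ be Riemann integrable on $\R/\mathbb Z$. Let $Q$ be the circulant matrix with eigenvalues $\phi(a^2/N)$, $a\in\mathbb Z/N\mathbb Z$. Approximate $\phi^k$ from above and below by trigonometric polynomials. Since quadratic Gauss sums have modulus $\sqrt N$, the entries of $Q^k-\int\phi^k$ tend to zero uniformly. Taking $\phi$ to be a quantile function realizes every compactly supported $\mu$ on $[0,\infty)$ by an explicit matrix.

\section{Applications to Estimation and Coding}

\subsection{Optimal Errors}

\begin{corollary}\label{cor:mmse}
In Theorem~\ref{thm:main}, suppose that neither $P$ nor $\mu$ is a point mass and that $V$ has a unique global minimizer $\gamma_\star$. Let $r_\star=r(\gamma_\star)$ and let $\hat x$ be the posterior mean. Then
\[
N^{-1}\E\|AD(x-\hat x)\|^2\to r_\star m_P(r_\star).
\]
If the least eigenvalue of $Q$ stays bounded away from zero, then $N^{-1}\E\|x-\hat x\|^2\to m_P(r_\star)$. For general $Q$ the latter holds when one also observes $\sqrt h\,x+w'$, with independent noise $w'$, and lets $h\downarrow0$ after $N\to\infty$.
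\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to $tQ+h$. After a change of variable the limit is
\begin{equation}\label{eq:th}
\inf_{\gamma>h/t}\big\{\psi_P(t\,r(\gamma)+h)+L(\gamma)+\log g(\gamma)\big\}.
\end{equation}
For $(t,h)$ near $(1,0)$, Remark~\ref{rem:crit} confines the minimizers to a compact subset of $(0,\infty)$. By the envelope theorem, the partial derivatives of \eqref{eq:th} at $(1,0)$ are $r_\star m_P(r_\star)$ and $m_P(r_\star)$, the second being one-sided if $h<0$ is not allowed. At finite $N$ the mutual information is concave in $(t,h)$, and the two errors are its partial derivatives (Fact~\ref{fact:MI} below). Limit points of derivatives of concave functions lie between the one-sided derivatives of the limit function.
\end{proof}

\subsection{Tight Frames Reach the Shannon Limit}

\begin{corollary}
Let $P$ be a finite constellation with entropy $H$, and fix $c>0$. Let $\mathcal I_\delta$ be the limit in Theorem~\ref{thm:main} for the frames of Example 1 with $t=e^{c/\delta}$. Then $\mathcal I_\delta\to\min(H,c)$ as $\delta\to0$.
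\end{corollary}

\begin{proof}
The entropy and the channel capacity give $\mathcal I_\delta\le\min\{H,\delta\log(1+t\E|x_1|^2)\}$. If $\gamma\le\delta^{-2}$, then $V\ge L+\log g\ge\delta\log(1+t\delta^2)+\log(1-\delta)$, which tends to $c$. If $\gamma\ge\delta^{-2}$, then $r(\gamma)\ge\delta\gamma t/(\gamma+t)\to\infty$ uniformly, while $L+\log g\ge0$ by Jensen's inequality. So $V\ge H-o(1)$ there.
\end{proof}

Thus every incoherent tight frame of small rate conveys almost all of the signal as soon as the capacity exceeds the entropy. In this regime the replica equations also have a solution with $r=O(\delta)$, at which the state evolution of orthogonal AMP \cite{MaPing} stops with almost no information.

\section{Related Work}

\paragraph{Proofs of the replica formula.} For Gaussian i.i.d.\ matrices the formula was proved in \cite{RP,BMDK}. Barbier, Macris, Maillard and Krzakala \cite{BMMK} treated products of i.i.d.\ matrices with a Gaussian factor. Li, Fan, Sen and Wu \cite{LFSW} treated rotationally invariant matrices with a sufficiently narrow spectrum. These are the closest earlier results, and all of them use the randomness of $A$. The area argument of Montanari and Tse \cite{MT} turns the analysis of an algorithm into the formula, but only if the algorithm is optimal along the whole path of integration. Tulino, Caire, Verd\'u and Shamai \cite{TCVS} conjectured from simulations that Haar singular vectors can be replaced by the Fourier basis. Work on structured transforms in communications \cite{LCHZ} uses the replica prediction as its benchmark.

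\paragraph{Universality of message passing.} Our starting point is the method of \cite{DLS}. There, divergence-free functions of a Gaussian input are expanded in Hermite polynomials. A sign symmetry removes some terms, and delocalization makes all but the fully paired ones negligible. See \cite{DSL,WZF,GJKP} for extensions. We use the same ingredients, but on a function for which no recursion is available to unroll.

\paragraph{Other ideas that we use.} The resolvent form of the error covariance in Theorem~\ref{thm:structure} is predicted by the adaptive TAP theory of Opper and Winther \cite{OW}. The divergence-free correction is that of Ma and Ping \cite{MaPing}. Lemma~\ref{lem:gauss} is a limiting form of the regularity lemma for Gaussian polynomials of De and Servedio \cite{DS}; see also \cite{NP,HMP}. Revealing a few coordinates is the pinning device of Montanari \cite{Mon}. That a little side information rarely changes a posterior mean is also central to the work of Reeves and Pfister on Reed--Muller codes \cite{RPRM}. Our use of characteristics is inspired by the convex selection principle of Chen, Mourrat and Xia \cite{CMX}.

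\section{Proof Outline}

The proof has three parts.

\paragraph{(i) A Gaussian representation.} We first write the signal as a smooth function of Gaussian variables, and replace the known phases by an accurate noisy observation of them.

\begin{assumption}[Regular Model]\label{as:regular}
The \emph{sites} $\omega_j=(t_j,u_j)\in\R\times\C$, $j\le N$, are i.i.d.\ standard Gaussian, and
\[
X_j=\Big(\frac{u_j\,\varphi(t_j)}{\sqrt{|u_j|^2+1/\kappa}},\;u_j\Big)\in\C^2 .
\]
Here $\kappa>0$, and $\varphi:\R\to\C$ is smooth, compactly supported and not identically zero.
\end{assumption}

Collect the $X_j$ into $X\in\C^N\oplus\C^N$. For positive semidefinite matrices of sizes $2N$ and $N$, respectively, put
\[
J_N(M)=N^{-1}\MI(X;M^{1/2}X+w),\qquad I_N(M)=J_N(M\oplus\kappa)-J_N(0\oplus\kappa),\qquad \psi(r)=I_1(r).
\]

\begin{lemma}\label{lem:reduction}
It suffices to prove that $I_N(Q)\to\inf V$, with $\psi$ in place of $\psi_P$ in \eqref{eq:V}, for every regular model and every delocalized design with $Q\ge3c$ for some constant $c>0$.
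\end{lemma}

The proof is in Appendix~\ref{app:reduction}. We will use the following standard properties \cite{PV,PP,RPD}.

\begin{fact}\label{fact:MI}
Let $X$ have finite second moments. The map $M\mapsto\MI(X;M^{1/2}X+w)$ is concave. Its gradient is the error covariance $C_N(M)=\E(X-\hat X)(X-\hat X)^*$ of the posterior mean $\hat X$. This matrix is nonincreasing in $M$, and $C_N(M)\le(M+\gamma_0)^{-1}$ for $\gamma_0=1/\|\Cov X\|$.
\end{fact}

\paragraph{(ii) The error covariance is a resolvent.} Fix a nonprincipal ultrafilter on $\mathbb N$. From now on all limits in $N$ are taken along it. This loses nothing, since the value that we find does not depend on the ultrafilter.

Let $\cM$ be the algebra of norm-bounded sequences of $N\times N$ matrices, modulo those with $\|B\|_2=0$. Here $\tau(B)=\lim N^{-1}\Tr B_N$ and $\|B\|_2^2=\tau(B^*B)$. This tracial ultraproduct is a finite von Neumann algebra \cite{SS}. By Fact~\ref{fact:MI}, $I(M)=\lim I_N(M_N)$ is well defined, increasing and Lipschitz on its positive cone.

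Let $\cD\subset\cM$ consist of the $B$ with $\sum_{i,j}|B_{ij}|^4=o(N)$, or equivalently $\sum_i\max_j|B_{ij}|^2=o(N)$. This subspace is closed under adjoints and under bounded $\|\cdot\|_2$-limits, and $\tau$ vanishes on it.

\begin{definition}[Local Algebra]
$\cS=\{\Gamma\in\cM:\ \Gamma\cD\subset\cD,\ \cD\Gamma\subset\cD\}$.
\end{definition}

Diagonal and banded matrices are typical elements of $\cS$. It is a unital $*$-algebra closed under bounded $\|\cdot\|_2$-limits. So it is a von Neumann subalgebra, and has a trace-preserving conditional expectation $\ES$. Since $\tau(\Gamma B)=0$ for $\Gamma\in\cS$ and $B\in\cD$, the map $\ES$ vanishes on $\cD$. Definition~\ref{def:design} therefore gives
\begin{equation}\label{eq:scalar}
\ES\,\phi(Q)=\int\phi\,d\mu\qquad\text{for every continuous }\phi .
\end{equation}
This is our only use of delocalization of $Q$. The main technical result holds for every matrix.

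\begin{theorem}\label{thm:structure}
Under Assumption~\ref{as:regular}, for every positive invertible $M\in\cM$ there is $\Gamma(M)\in\cS$ such that, with $C(M)=(M+\Gamma(M))^{-1}$:
\begin{enumerate}
\item $\gamma_0\le\Gamma(M)\le\gamma_1$, where $\gamma_1$ depends only on the model and an upper bound for $\|M\|$.
\item $I(M')\le I(M)+\tau\big(C(M)(M'-M)\big)$ for all $M'\ge0$.
\item $C(M')\le C(M)$ whenever $M'\ge M$.
\end{enumerate}
\end{theorem}

\paragraph{(iii) Integration along characteristics.} Theorem~\ref{thm:structure} is a first-order partial differential equation for $I$. Its characteristics join any $M$ to an element of $\cS$. The function $I$ has kinks at phase transitions, but we show that a characteristic followed towards $\cS$ never meets one. This yields a lower bound.

\begin{proposition}\label{prop:lower}
Let $M\in\cM$ be positive and invertible, and let $\eta>0$. There is a Hermitian $H\in\cS$ with $\|H\|\le\eta$ such that $E=\ES C(M+H)$ satisfies
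\[
I(M)\ge\tau\big[\psi(R)+\log(M+\Gamma')+\log E\big]-\eta
\]
for all positive $R,\Gamma'\in\cS$ with $R+\Gamma'=E^{-1}$.
\end{proposition}

Applied along one particular characteristic, the same bound also gives the matching upper bound.

\subsection{Proof ideas for Theorem~\ref{thm:structure}}

Take a row vector $v$ with small entries, and let $\Phi$ be the divergence-free version of the Bayes estimate of $vX$. Locality of $\Gamma$ will follow once we know that $\Phi$ is nearly independent of each single site.

As a warm-up, let $M$ be scalar. Then $\Phi$ is a sum of small independent terms. Each tensor in its Hermite expansion is a direct sum of small blocks, so all partial contractions vanish and only full pairings survive. We call such tensors primitive. For general $M$ we have no formula for $\Phi$, and we use two further ideas to show that it is still primitive.

\paragraph{Idea 1: Translations.} In the limit, every polynomial is a function of jointly Gaussian primitives $G$. An observer who is told a small random set of sites and a little of the noise can resample them, and so can evaluate $\Phi(G+h)$ for any shift $h$. Such an observer typically knows hardly more than one who sees only the data.

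\paragraph{Idea 2: Rotations.} Knowing all translates of a function determines its argument only up to a period, as $\sin G$ shows. But if a nonzero function on $\C$ satisfies $\Phi(e^{\ii\theta}G)=e^{\ii\theta}\Phi(G)$, its periods form a proper closed subgroup invariant under rotations, which must be trivial. We prove an infinite-dimensional version of this. It is the step that needs phases.

\subsection{Outline for the remaining paper}

Section~\ref{sec:structure} states the ingredients of Theorem~\ref{thm:structure} and deduces the theorem. Sections~\ref{sec:gauss} and~\ref{sec:rigid} prove those ingredients. Section~\ref{sec:lower} proves Proposition~\ref{prop:lower}, and Section~\ref{sec:final} proves Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:structure}}\label{sec:structure}

We work with $J_N$ and return to $I_N$ at the end. Let $M$ be a bounded sequence of $2N\times2N$ matrices with $M\ge c>0$, and keep the normalization $\tau=\lim N^{-1}\Tr$. Let $W_s$ be a complex Brownian motion with covariance $sM^{-1}$, independent of the sites. For $1/2\le s\le1$ put
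\[
Y_s=X+W_s,\qquad C_s=C_N(M/s),\qquad\Gamma_s=C_s^{-1}-M/s .
\]
By Fact~\ref{fact:MI}, $\Gamma_s\ge\gamma_0$ and $C_s\ge C_N(2\sup\|M\|)$. The last matrix is a direct sum of copies of one $2\times2$ block. That block is nonsingular, because the two coordinates of $X_1$ are linearly independent and the posterior is equivalent to the prior. Hence $\Gamma_s\le\gamma_1$.

\subsection{Key Results}

\subsubsection{Hermite Expansions in the Limit}

The joint law of finitely many tight sequences $Z_N$ of random variables converges along the ultrafilter. By Kolmogorov's extension theorem, all the limits $Z=\lim Z_N$ can be defined on one probability space. A sequence of $\sigma$-fields $\cF_N$ defines the $\sigma$-field $\cF$ generated by limits of $\cF_N$-measurable sequences. If $Z_N$ is uniformly integrable, testing against bounded continuous functions shows that $\E[Z|\cF]=\lim\E[Z_N|\cF_N]$.

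Let $\fh$ be the real Gaussian Hilbert space spanned by the sites and the Brownian motion at size $N$. For a symmetric tensor $U\in\fh^{\otimes d}$, let $\mathsf H(U)$ be the associated Hermite polynomial of degree $d$. Let $\cW_d$ be the space of limits $\lim\mathsf H(U_N)$ with $\|U_N\|$ bounded. All moments converge, by hypercontractivity. So $\cW_d$ is an ultraproduct of Hilbert spaces, and in particular it is closed.

\begin{definition}[Primitives]
A bounded sequence $U_N\in\fh^{\otimes d}$ of symmetric tensors, $d\ge1$, is primitive if, for every $0<k<d$, its operator norm as a map $\fh^{\otimes k}\to\fh^{\otimes(d-k)}$ tends to zero. Let $\cG_d\subset\cW_d$ be the corresponding set of limits, and let $\cG=\bigoplus_d\cG_d$. For a sequence of subspaces $\fk\subset\fh$, define $\cG(\fk)$ in the same way from tensors over $\fk$.
\end{definition}

\begin{lemma}\label{lem:gauss}
\begin{enumerate}
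\item $\cG$ is a Gaussian Hilbert space.
\item $\cW_d$ is the closed span of the Wick products of primitives whose degrees add up to $d$. Hence $L^2(\sigma(\cG))=\bigoplus_{d\ge0}\cW_d$.
\item On this space, $\E[\,\cdot\,|\fk]$ equals $\E[\,\cdot\,|\cG(\fk)]$. It maps $\cG_d$ onto $\cG_d(\fk)$.
\end{enumerate}
\end{lemma}

Let $\cL\subset\cG_1$ be the closed span of the coordinates of all limits $\lim\omega_{j_N}$, which we again call sites. Let $\cH=\cG\ominus\cL$, and let $\Pi$ be the orthogonal projection onto its complexification. Elements of $\cH$ are centered and independent of every site.

\subsubsection{The Divergence-Free Estimator}

Fix $0<\epsilon<1/10$ and put $s_k=1-(k+1)\epsilon$ for $0\le k\le4$. For a bounded sequence of row vectors $v\in\C^{2N}$, define
\[
\zeta=v\big(X-\Gamma_{s_0}^{-1}(M/s_0)W_{s_0}\big),\qquad\Phi=\E[\zeta|Y_{s_0}],\qquad\tilde v=v\,\Gamma_{s_0}^{-1}C_{s_0}^{-1}.
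\]
Both variables are bounded in every $L^q$, $q<\infty$. The difference $\zeta-\tilde vX$ is a linear function of $Y_{s_0}$, so $\zeta-\Phi=\tilde ve$ with $e=X-\E[X|Y_{s_0}]$. Since $\E eX^*=C_{s_0}=-\E eW_{s_0}^*$, we get
\begin{equation}\label{eq:divfree}
\E\big[(\zeta-\Phi)X^*\big]=v\,\Gamma_{s_0}^{-1},\qquad\E\big[\Phi W_{s_0}^*\big]=0 .
\end{equation}
The \emph{rotation} $(t_j,u_j,W)\mapsto(t_j,e^{\ii\theta}u_j,e^{\ii\theta}W)$ preserves the law and multiplies $X$, $Y_s$, $\zeta$ and $\Phi$ by $e^{\ii\theta}$. Hence also $\E[\Phi W_{s_0}]=0$. So $\Phi$ is uncorrelated with all of the noise. By Gaussian integration by parts, this is the divergence-free property.

\subsubsection{Revealing a Few Sites}

Let $S\subset\{1,\dots,N\}$ contain each index independently with probability $\epsilon^2$, and write $\E_S$ for the average over $S$. Let $X_S$ and $v_S$ be $X$ and $v$ with the sites outside $S$ set to zero. Put $\cF_s=\sigma(\omega_S,\,Y_{s'}:s'\ge s)$.

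\begin{lemma}\label{lem:pin}
$\lim N^{-1}\E_S\E\|\E[X|\cF_{s_3}]-\E[X|Y_{s_0}]\|^2\le\rho$, where $\rho=\tau(C_{s_0}-C_{s_4})+K\epsilon$.
\end{lemma}

\begin{proof}
Observe $X$ with precision matrix $M/s_3+h$, for $0\le h\le c\epsilon$. Let $j(h)$ be the mutual information, and let $j_S(h)$ be the mutual information given $\omega_S$. The difference $j-j_S$ is the information about $\omega_S$. It can only increase when the other sites are given, so it lies in $[0,K|S|]$. By concavity, for $h=c\epsilon$,
\[
j_S'(0)\ge\frac{j_S(h)-j_S(0)}h\ge j'(h)-\frac{K|S|}{h}\ge\Tr C_{s_4}-\frac{K|S|}{c\epsilon},
\]
where we used $M/s_3+c\epsilon\le M/s_4$. The squared distance in the lemma equals $\Tr C_{s_0}-j_S'(0)$, and $\E_S|S|=\epsilon^2N$.
\end{proof}

Since $\tau(C_s)$ is monotone and bounded, $\rho\to0$ as $\epsilon\to0$. We take $K\ge1$ here, so that $\rho\ge\epsilon$.

\subsubsection{Rigidity}

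The next result combines Ideas 1 and 2. It says that the primitive part of a smoothed version of $\Phi$ is orthogonal to the error of the slightly better informed observer.

\begin{proposition}\label{prop:rigid}
Fix $\epsilon$ and $v$. Let $\mathcal E_N$ be families of subsets with $\mathbb P(S\in\mathcal E_N)\ge1/2$. There are deterministic $S=S_N\in\mathcal E_N$ and $s=s_N\in[s_3,s_2]$ such that
\[
\xi=\lim\big(\zeta-\E[\zeta|\cF_s]\big)\qquad\text{and}\qquad f=\lim\E[\Phi\,|\,\omega_{S^c},W_{s_2}]
\]
satisfy $\E[\,\overline\xi\;\Pi f\,]=0$.
\end{proposition}

\subsection{Proof of Theorem~\ref{thm:structure}}

\begin{proof}
Regard $C_s$ and $\Gamma_s$ as $2\times2$ matrices over $\cM$. As $s\uparrow1$, $C_s$ increases and so converges in $\|\cdot\|_2$ to a limit $C$. Then $\Gamma_s\to\Gamma=C^{-1}-M$, and $\gamma_0\le\Gamma\le\gamma_1$. By Fact~\ref{fact:MI}, $C_s$ is a supergradient of $J=\lim J_N$ at $M/s$. So $C$ is a supergradient at $M$.

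\emph{Monotonicity.} Let $M\le M'$ in the limit, with arbitrary representing sequences. The sequence $M''=M+(M'-M)_+$ dominates both and represents $M'$. So $C''_s\le C_s$ and $C''_s\le C_s'$. Wherever $s\mapsto J(M'/s)$ is differentiable, the two supergradients satisfy $\tau(M'C_s'')=\tau(M'C_s')$, which forces $C''_s=C'_s$. Hence $C'\le C$. The case $M=M'$ shows that $C$ does not depend on the representing sequence.

\emph{Locality.} In this step $K$ does not depend on $\epsilon$. Let $B$ be a $2\times2$ matrix over $\cD$. For each row $v$ of $B_N$ put
\[
\eta(S)^2=\E\big|\E[\zeta|\cF_{s_3}]-\Phi\big|^2+\|v_S\|^2 .
\]
The matrix $B\Gamma_{s_0}^{-1}C_{s_0}^{-1}$ is bounded. So by Lemma~\ref{lem:pin}, the sum of $\E_S\eta^2$ over the rows is at most $(K\rho+o(1))N$. Call a row good if $\E_S\eta^2\le\sqrt\rho$ and $\|v\|_\infty\le\theta_N$. If $\theta_N\to0$ slowly enough, all but a fraction $K\sqrt\rho+o(1)$ of the rows are good.

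Take any sequence of good rows. The Hermite coefficients of $vX$ are direct sums over sites of blocks of size $O(\theta_N)$, and the expansion converges uniformly in $N$. The noise is orthogonal to $\cL$. Hence $\Pi\zeta=\zeta$.

Apply Proposition~\ref{prop:rigid} with $\mathcal E_N=\{S:\eta(S)^2\le2\sqrt\rho\}$. The $\sigma$-fields $\cF_s$ are nested, so $\xi$ is within $K\rho^{1/4}$ of $\zeta-\Phi$ in $L^2$. For the same reason, $\Phi$ is within $K\rho^{1/4}$ of
\[
\E[\zeta|\cF_{s_2}]=\zeta-\tilde v\big(X-\E[X|\cF_{s_2}]\big).
\]
The last term is a function of $(\omega_{S^c},W_{s_2})$, and $\zeta$ is within $K(\|v_S\|+\sqrt\epsilon)$ of such a function. So $f$ is within $K\rho^{1/4}$ of $\Phi$. Now $\E|\Phi|^2=\E[\overline\zeta\Phi]=\E[\overline\zeta\,\Pi\Phi]$, and therefore
\[
\E|\Phi-\Pi\Phi|^2=\E\big[\,\overline{(\zeta-\Phi)}\;\Pi\Phi\big]=\E\big[\,\overline{(\zeta-\Phi)}\;\Pi\Phi\big]-\E\big[\,\overline\xi\;\Pi f\big]\le K\rho^{1/4}.
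\]
Thus $\zeta-\Phi$ is within $K\rho^{1/8}$ of a centered variable independent of every site. By \eqref{eq:divfree}, $\lim\|v\Gamma_{s_0}^{-1}\|_\infty^2\le K\rho^{1/4}$. Choosing the worst good row for each $N$ gives
\[
\lim\frac1N\sum_i\max_j\big|(B\Gamma_{s_0}^{-1})_{ij}\big|^2\le K(\rho^{1/4}+\sqrt\rho).
\]
Letting $\epsilon\to0$, the blocks of $B\Gamma^{-1}$ lie in $\cD$. Since $B$ was arbitrary and $\Gamma$ is Hermitian, the blocks of $\Gamma^{-1}$ lie in $\cS$. So do the blocks of $\Gamma$.

\emph{Return to $I$.} For $M\in\cM$, apply the above to $M\oplus\kappa$, and let $C(M)$ be the upper left block of $C$. Claims 2 and 3 are inherited. Moreover $C(M)=(M+\Gamma(M))^{-1}$ with $\Gamma(M)=\Gamma_{11}-\Gamma_{12}(\kappa+\Gamma_{22})^{-1}\Gamma_{21}$. This Schur complement belongs to $\cS$ and lies between $\gamma_0$ and $\gamma_1$.
\end{proof}

\section{Proof of Lemma~\ref{lem:gauss}}\label{sec:gauss}

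\begin{proof}
For primitives $G_i=\lim\mathsf H(U_i)$, let $[G_1\cdots G_m]$ be the limit of the Hermite polynomial of the symmetrized tensor $U_1\otimes\dots\otimes U_m$. Let $G=\lim\mathsf H(U)$ be another primitive. By the product formula \cite{Janson}, $G\cdot[G_1\cdots G_m]$ is a sum over all ways of contracting some indices of $U$ with indices of the $U_i$.

Contracting some but not all indices of a primitive tensor with a bounded tensor gives a tensor of vanishing norm. Further contractions with bounded tensors keep the norm small. So a term survives only if nothing is contracted, or if all indices of $U$ are matched with all indices of a single $U_i$. That is,
\[
G\cdot[G_1\cdots G_m]=[G\,G_1\cdots G_m]+\sum_{i=1}^m\E[GG_i]\;[G_1\cdots G_{i-1}G_{i+1}\cdots G_m].
\]
Nonempty brackets have mean zero, so iterating this gives Wick's formula for all mixed moments. The primitives are therefore jointly Gaussian, and the brackets are their Wick products.

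By the definition of the operator norm, $U$ is primitive exactly when it is asymptotically orthogonal to every product $U'\otimes U''$ of bounded tensors of positive orders. So $\cG_d$ is the orthogonal complement in $\cW_d$ of such products. In particular it is closed, and claim 2 follows by induction on $d$.

Finally, conditioning on $\fk$ applies the projection onto $\fk$ to each index of a tensor. This increases none of the operator norms, so it maps $\cG_d$ onto $\cG_d(\fk)$. It maps $\cW_d$ to limits of polynomials over $\fk$, and these are $\sigma(\cG(\fk))$-measurable by claim 2 for $\fk$. This proves claim 3.
\end{proof}

\section{Proof of Proposition~\ref{prop:rigid}}\label{sec:rigid}

In this section constants may depend on $\epsilon$. We use real coordinates. So $X$ has entries $X_{j\alpha}$, $1\le\alpha\le4$, and $W_s$ has covariance $s\Sigma$, with $\Sigma$ and $\Sigma^{-1}$ bounded.

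Let $\cN$ be the operator equal to $d$ on Hermite polynomials of degree $d$, and on $\cW_d$. At finite $N$,
\[
\langle Z,\cN Z\rangle=\E\|\nabla Z\|^2,\qquad\E|\cN Z|^2=\E\|\nabla Z\|^2+\E\|\nabla^2Z\|_{\rm HS}^2 .
\]
If $Z_N$ is bounded in $L^2$ and one of these quantities is bounded, its Hermite expansion converges uniformly in $N$. The limit then lies in $L^2(\sigma(\cG))$ and obeys the same bound. By Lemma~\ref{lem:gauss}, orthonormal $G_k\in\cG_{d_k}$ satisfy
\begin{equation}\label{eq:sobolev}
\sum_kd_k\,\E|\partial_{G_k}Z|^2\le\langle Z,\cN Z\rangle .
\end{equation}
For $h\in\cG$, let $T_h$ be the Cameron--Martin shift, which replaces each $G\in\cG$ by $G+\E[hG]$. It satisfies $\E[T_hZ]=\E[Ze^{h-\E h^2/2}]$, and so maps $L^2$ continuously into $L^{3/2}$ \cite{Janson}.

\begin{proof}
\textbf{Step 1: Smoothness.} Let $F=\E[\Phi|\omega,W_{s_1}]$, which does not depend on $S$. At finite $N$, $F$ is a function of $Y_{s_1}$ and $f$ is a function of $Y_{s_2}-X_S$. Each is an average of $\Phi$ over independent variables that include a noise increment of duration $\epsilon$. Up to bounded linear maps, the first two derivatives of these functions are Hermite coefficients of $\Phi$ in that increment. By Bessel's inequality their Hilbert--Schmidt norms are bounded in $L^2$. The map $\omega_j\mapsto X_j$ has bounded first and second derivatives. So the chain rule shows that $\E|\cN F|^2$ and $\E|\cN f|^2$ are bounded, for any choice of $S$.

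\textbf{Step 2: Choice of $S$.} Let $\fk$ be spanned by the sites and $W_{s_1}$. By Lemma~\ref{lem:gauss}, $F$ is measurable with respect to $\cL$ and a separable space $\cH_F=\bigoplus_d\cH_{F,d}$, where $\cH_{F,d}\subset\cH\cap\cG_d(\fk)$. Let $\fr$ be spanned by the sites in $S$ and the noise increments on $[s_2,s_1]$.

For $h\in\cH_{F,d}$, expand $h_N$ in Hermite monomials in the sites and in orthonormal coordinates of $W_{s_1}$. Conditioning on $\fr$ keeps these monomials orthogonal. It deletes those that involve a site outside $S$. It multiplies the squared norm of each other one by $\epsilon/s_1$ per degree in the noise. So $\E|\E[h_N|\fr]|^2$ has mean at least $\epsilon^{2d}\E h_N^2$ over $S$.

Adding or removing a site $j$ changes this quantity by at most the total weight $\beta_j$ of the monomials that involve $j$. We have $\sum_j\beta_j\le d\,\E h_N^2$. Also $\max_j\beta_j\to0$, by primitivity if $d\ge2$ and by orthogonality to $\cL$ if $d=1$. By the Efron--Stein inequality, the variance over $S$ tends to zero. A diagonal argument over a countable dense set now gives $S_N\in\mathcal E_N$ such that, in the limit,
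\begin{equation}\label{eq:generic}
\E\big|\E[h|\fr]\big|^2\ge\epsilon^{2d}\,\E h^2\qquad\text{for all $d$ and all }h\in\cH_{F,d}.
\end{equation}

\textbf{Step 3: Translates of $f$ are observable.} We claim that $T_hf$ is $\cF_{s_2}$-measurable for every $h\in\cH$ with finitely many nonzero graded components.

Each site lies in $\fr$ or in $\fr^\perp$. So conditioning on either space preserves $\cL$, and hence $\cH$. Put $h'=\E[h|\fr^\perp]$. By \eqref{eq:generic}, the compression of $\E[\,\cdot\,|\fr]$ to each $\cH_{F,d}$ is invertible. So there is $k\in\cH\cap\cG(\fr)$ with the same projection on $\cH_F$ as $h'$, and then $T_kF=T_{h'}F$. Since $f=\E[F|\fr^\perp]$ and $k$ is independent of $\fr^\perp$, Lemma~\ref{lem:gauss} gives
\[
T_hf=T_{h'}f=\E[T_{h'}F\,|\,\cG(\fr^\perp)]=\E[T_kF\,|\,\cG(\fr^\perp)]=\E\big[Fe^{k-\E k^2/2}\,\big|\,\fr^\perp\big].
\]
Replace the exponential by a bounded continuous function $\chi(k)$. The right side becomes the limit of $\E[F_N\,\chi(k_N)|\fr^\perp]$. This is a function of $Y_{s_2}-X_S$, because $Y_{s_1}$ is the sum of $Y_{s_2}-X_S$ and an $\fr$-measurable vector. Removing the truncation proves the claim.

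\textbf{Step 4: Choice of $s$.} At finite $N$ let $\xi_s=\zeta-\E[\zeta|\cF_s]=\tilde v(X-\E[X|\cF_s])$ and $z_s=\E[\xi_sX|\cF_s]$. The variable $\xi_s$ is $\tilde vX_{S^c}$ minus a function of $Y_s-X_S$, and that function has gradient $(s\Sigma)^{-1}z_s$. The formula for the derivative of the error covariance \cite{PP} reads
\[
\frac d{ds}\E|\xi_s|^2=s^{-2}\,\E\big[z_s^*\Sigma^{-1}z_s\big].
\]
Since $\E|\xi_s|^2$ is bounded, some $s_N\in[s_3,s_2]$ has $\E\|z_s\|^2\le K$. For this choice, $\langle\xi,\cN\xi\rangle<\infty$, $\xi$ has all moments, and $\E[\xi|\cF_{s_2}]=0$.

\textbf{Step 5: The rotation identity.} For a site $j\notin S$, let $a_{j\alpha}$ be the $(j,\alpha)$ entry of $(s_2\Sigma)^{-1}W_{s_2}$. For $j\in S$ put $a_{j\alpha}=0$. These variables have a bounded Gram matrix, and their limits lie in $\cH\cap\cG_1$. For $j\notin S$, shifting by $a_{j\alpha}$ moves exactly one entry of $Y_{s_2}$ by one unit. Hence
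\begin{equation}\label{eq:local}
\nabla_{\omega_j}f=\sum_\alpha(\nabla_{\omega_j}X_{j\alpha})\,\partial_{a_{j\alpha}}f,\qquad\E\,\partial_{a_{j\alpha}}f=\E[\Phi\,a_{j\alpha}]=0 .
\end{equation}
The last equality is the divergence-free property. By Step 1, both identities pass to the limit.

The rotation preserves $\cL$, $\cH$ and each $\cG_d$, and acts on $\cW_d$ with integer frequencies of size at most $d$. So we can choose countably many sites $\omega_j$ and orthonormal $G_k\in\cH\cap\cG_{d_k}$ such that:
\begin{itemize}
\item $f$ and $\xi$ are functions of these independent variables;
\item each corresponding $a_{j\alpha}$ is a finite combination of the $G_k$;
\item the $G_k$ come in rotation-invariant blocks of size one or two.
\end{itemize}
Write a dot for the derivative at $\theta=0$ under the rotation. Then $\dot G_k=qG_{k'}$ with $k'$ in the same block and $|q|\le d_k$. Since $\dot f=\ii f$, the chain rule and \eqref{eq:local} give
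\begin{equation}\label{eq:ward}
\ii f=\sum_k\dot G_k\,\partial_{G_k}f+\sum_{j,\alpha}\dot X_{j\alpha}\,\partial_{a_{j\alpha}}f .
\end{equation}
Summed over whole blocks and sites, the series converges in $L^2$. Indeed, the generators of the rotations of the separate blocks and sites commute with each other and with $\cN$, their partial sums are bounded in modulus by $\cN$, and $\cN f\in L^2$.

Let $\cB$ be the $\sigma$-field generated by the $T_hf$, with $h$ in the finite span of the $G_k$. It is invariant under these shifts, and it measures the derivatives of $T_hf$ in these directions. By Steps 3 and 4, $\E[\xi|\cB]=0$. Put
\[
c_k=\E[\,\overline\xi\,\dot G_k|\cB],\qquad c_{j\alpha}=\E[\,\overline\xi\,\dot X_{j\alpha}|\cB].
\]
Apply $T_h$ to \eqref{eq:ward}. This fixes the $\dot X_{j\alpha}$ and adds constants to finitely many $\dot G_k$. Multiply by $\overline\xi$ and condition on $\cB$. The left side and the terms with the constants vanish, leaving
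\begin{equation}\label{eq:ward2}
\sum_kc_k\,T_h\partial_{G_k}f+\sum_{j,\alpha}c_{j\alpha}\,T_h\partial_{a_{j\alpha}}f=0\qquad\text{almost surely.}
\end{equation}

\textbf{Step 6: Averaging over the shift.} We first bound the coefficients. Step 4 and Jensen's inequality give $\sum\E|c_{j\alpha}|^2<\infty$. For bounded $\cB$-measurable $Z$,
\[
0=\E\big[\,\overline\xi\;T_{tG_k}Z\big]=\E\big[Z\,e^{tG_k-t^2/2}\;T_{-tG_k}\overline\xi\,\big].
\]
Differentiating at $t=0$ gives $\E[\overline\xi G_k|\cB]=\E[\partial_{G_k}\overline\xi|\cB]$. So $\sum\E|c_k|^2/d_k<\infty$, by \eqref{eq:sobolev}.

Let $\mathcal K$ be the Hilbert space of sequences with $\sum d_k|z_k|^2<\infty$. The gradient $\nabla f=(\partial_{G_k}f)_k$ lies in $L^2(\mathcal K)$. By the bounds just proved, \eqref{eq:ward2} has the form $\Lambda(T_h\nabla f)=0$, where $\Lambda$ is a random bounded linear functional on $\mathcal K$ that does not depend on $h$.

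Take the first $m$ sites, and $n\ge m$ so large that $G_1,\dots,G_n$ span their $a_{j\alpha}$. By Fubini's theorem, almost surely $\Lambda(T_h\nabla f)=0$ for Lebesgue-almost every $h$ in this span. By the first identity in \eqref{eq:local}, $f$ depends on these sites only through a shift by $\sum X_{j\alpha}a_{j\alpha}$. So resampling these sites together with $G_1,\dots,G_n$ changes $\nabla f$ into $T_h\nabla f$, for a random $h$ whose conditional law has a density. Averaging over the resampled variables gives
\[
\Lambda\big(\E[\nabla f\mid\text{all the other variables}]\big)=0 .
\]
Let $m\to\infty$. By reverse martingale convergence and the zero-one law, $\Lambda(\E\nabla f)=0$. The terms with $a_{j\alpha}$ vanish by the second identity in \eqref{eq:local}. Taking expectations, we obtain
\[
\E\Big[\,\overline\xi\,\sum_k\E[fG_k]\,\dot G_k\Big]=0 .
\]
The sum is the derivative of $\Pi f$ under the rotation. Since $\Pi$ commutes with the rotation, it equals $\ii\,\Pi f$.
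\end{proof}

\section{Proof of Proposition~\ref{prop:lower}}\label{sec:lower}

We begin with two lemmas. The first is in the spirit of the Zamir--Feder inequality \cite{ZF}.

\begin{lemma}\label{lem:diag}
$I(R)\ge\tau(\psi(R))$ for every $R\ge0$, with equality for scalars.
\end{lemma}

\begin{proof}
Work at finite $N$. Since the sites are independent, $I_N(t)=\psi(t)$, and the gradient of $NI_N$ at a scalar $t$ is $\psi'(t)$. By Fact~\ref{fact:MI}, the gradient at $\min(R,t)$ is at least $\psi'(t)$. So $\frac d{dt}I_N(\min(R,t))\ge\psi'(t)N^{-1}\Tr\mathbf 1_{\{R>t\}}$. Integrate over $t\ge0$.
\end{proof}

The second describes the characteristics. Let $2c\le M_1\le\lambda_+$ in $\cM$, and let $\Gamma\in\cS$ be positive and invertible. From here on, for $0\le s\le1$, we write
\begin{equation}\label{eq:char}
C_1=(M_1+\Gamma)^{-1},\qquad E=\ES C_1,\qquad C_s=E+s(C_1-E),\qquad M_s=C_s^{-1}-\Gamma .
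\end{equation}
The bounds $(\lambda_++\Gamma)^{-1}\le C_1\le(2c+\Gamma)^{-1}$ are preserved by $\ES$. So $2c\le M_s\le\lambda_+$, and $M_0\in\cS$. For Hermitian $\delta\in\cS$ with $\delta\ge-\Gamma$, put
\[
C_s^\delta=(M_s+\Gamma+\delta)^{-1},\qquad q_s(\delta)=\tau\big((C_1-E)\,\delta\,C_s^\delta\,\delta\big).
\]

\begin{lemma}\label{lem:char}
With $K$ depending only on $c$, $\lambda_+$ and bounds for $\|\Gamma\|$, $\|\Gamma^{-1}\|$, $\|\delta\|$:
\begin{enumerate}
\item $\tau\big((C_s^\delta-C_s)\,\partial_sM_s\big)=-q_s(\delta)$, and $|q_s(\delta)|\le K\|\delta\|_2^2$.
\item $\|\delta\|_2\le K\|E-\ES C_s^\delta\|_2$.
\item If $\delta\ge\delta_0$ or $\delta\le\delta_0$ for some Hermitian $\delta_0$, then $q_s(\delta)\ge-K\|\delta_0\|_2(\|\delta\|_2+\|\delta_0\|_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\partial_sM_s=-C_s^{-1}(C_1-E)C_s^{-1}$ and $C^\delta_s-C_s=-C_s(\delta-\delta C_s^\delta\delta)C_s$. Claim 1 follows because $C_1-E$ is orthogonal to $\cS$. Claim 2 follows from
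\[
\tau\big(\delta(E-\ES C^\delta_s)\big)=\tau\big(\delta(C_s-C_s^\delta)\big)=\tau(\delta C_s\delta C^\delta_s)\ge\|\delta\|_2^2/K .
\]
For claim 3, suppose first that $\delta=\pm T^2$ with $T\ge0$ in $\cS$. Then $1\pm TC_sT$ is positive and invertible, and $\delta-\delta C_s^\delta\delta=\pm T(1\pm TC_sT)^{-1}T$. Hence
\[
-q_s(\delta)=\frac d{ds}\,\tau\log(1\pm TC_sT).
\]
This is the derivative of a concave function of $s$. It vanishes at $s=0$, because $\delta C_0^\delta\delta\in\cS$. So $q_s(\delta)\ge0$.

In general put $\delta'=\pm\Gamma^{1/2}(\Gamma^{-1/2}\delta\Gamma^{-1/2})_\pm\Gamma^{1/2}$, with the upper signs if $\delta\ge\delta_0$ and the lower signs otherwise. Then $\delta'\ge-\Gamma$ and $q_s(\delta')\ge0$. If $Z\le Z'$, then $\|Z_+\|_2^2\le\tau(Z_+Z')$, so $\|Z_+\|_2\le\|Z'\|_2$. It follows that $\|\delta-\delta'\|_2\le K\|\delta_0\|_2$. Finally, the resolvent identity gives $|q_s(\delta)-q_s(\delta')|\le K\|\delta-\delta'\|_2(\|\delta\|_2+\|\delta'\|_2)$.
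\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Let $3c\le M\le\lambda_+$, with $c\le\gamma_0$. Fix a large $b\ge\max\{1,1/(c\gamma_0)\}$ and then a small $\varepsilon>0$. The constants $K$ depend on neither. All elements $H$ below are Hermitian and lie in $\cS$.

\textbf{Step 1: A starting point away from the kinks.} Consider $I(M+H)+b\|H\|_2^2$ on the set $\|H\|\le c$. By claim 2 of Theorem~\ref{thm:structure}, replacing $H$ by $H'=-\ES C(M+H)/(2b)$ lowers it by at least $b\|H-H'\|_2^2$. So there is an $\varepsilon$-minimizer $H_1$ with $-1/(2b\gamma_0)\le H_1\le0$.

Put $M_1=M+H_1$ and $\Gamma=\Gamma(M_1)$, and use the notation \eqref{eq:char}. The same replacement shows that $b\|H_1+E/(2b)\|_2^2\le\varepsilon$. Together with near-minimality, this gives
\begin{equation}\label{eq:touch}
I(M_1+H)\ge I(M_1)+\tau(EH)-2b\|H\|_2^2-2\varepsilon\qquad\text{for }\|H\|\le c/2 .
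\end{equation}

\textbf{Step 2: Propagating \eqref{eq:touch}.} Let $b_s=(3-s)b$ and
\[
p(s,H)=I(M_s+H)-\tau\log(M_s+\Gamma)-\tau(EH)+b_s\|H\|_2^2 .
\]
Let $p_*(s)$ be its infimum over those $H$ with $\|H\|\le c/2$ that satisfy $H\ge0$ or $H\le0$. The defect $\Delta(s)=p(s,0)-p_*(s)$ is nonnegative and Lipschitz, and $\Delta(1)\le2\varepsilon$ by \eqref{eq:touch}.

Fix $s$, and put $\delta_H=H+\Gamma(M_s+H)-\Gamma$ and $Z_H=E-\ES C(M_s+H)$. Then $\delta_H\ge-\Gamma$ and $C(M_s+H)=C_s^{\delta_H}$. Theorem~\ref{thm:structure} and Lemma~\ref{lem:char} give
\begin{align}
p(s,H')&\le p(s,H)-\tau\big(Z_H(H'-H)\big)+b_s\big(\|H'\|_2^2-\|H\|_2^2\big),\label{eq:pH}\\
p(s+t,H)&\le p(s,H)-t\big(q_s(\delta_H)+b\|H\|_2^2\big)+Kt^2,\label{eq:ps}
\end{align}
where $t$ may have either sign. The elements $\pm(Z_H)_\pm/(2b_s)$ are allowed in the infimum. Using them in \eqref{eq:pH} with $H=0$ shows that
\begin{equation}\label{eq:Z0}
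\|Z_0\|_2^2\le24\,b\,\Delta(s).
\end{equation}
By \eqref{eq:ps} and Lemma~\ref{lem:char}, $|\partial_sp(s,0)|=|q_s(\delta_0)|\le K\|Z_0\|_2^2$ wherever the derivative exists.

Now let $H$ run along a minimizing sequence for $p_*(s)$. Suppose that $H\ge0$; the other case is symmetric. Taking $H'=(Z_H)_+/(2b_s)$ in \eqref{eq:pH} lowers $p$ by at least $b_s\|H-H'\|_2^2$. So $\|(Z_H)_+\|_2\le6b\|H\|_2+o(1)$. Claim 3 of Theorem~\ref{thm:structure} gives $Z_H\ge Z_0$ and $\delta_H\ge\delta_0$, and in particular $\|(Z_H)_-\|_2\le\|Z_0\|_2$. Claims 2 and 3 of Lemma~\ref{lem:char} now yield
\[
-q_s(\delta_H)\le K\|Z_0\|_2\big(b\|H\|_2+\|Z_0\|_2\big)+o(1)\le b\|H\|_2^2+Kb\|Z_0\|_2^2+o(1).
\]
By \eqref{eq:ps}, $p_*'(s)\le Kb\|Z_0\|_2^2$ almost everywhere. With \eqref{eq:Z0} this gives $\Delta'\ge-Kb^2\Delta$. By Gronwall's inequality, $\Delta(s)\le2\varepsilon e^{Kb^2}$ on $[0,1]$.

\textbf{Step 3: Conclusion.} Let $o(1)$ now refer to $\varepsilon\to0$ with $b$ fixed. By Step 2, $\|Z_0\|_2=o(1)$ uniformly in $s$, and so $p(1,0)=p(0,0)+o(1)$. That is,
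\[
I(M_1)=I(M_0)+\tau\log(M_1+\Gamma)+\tau\log E+o(1).
\]
Let $R+\Gamma'=E^{-1}$, so that $R-M_0=\Gamma-\Gamma'\in\cS$. Lemma~\ref{lem:diag}, the supergradient inequality at $M_0$, and concavity of $\tau\log$ give
\begin{align*}
\tau(\psi(R))\le I(R)&\le I(M_0)+\tau\big(E(\Gamma-\Gamma')\big)+o(1),\\
\tau\log(M+\Gamma')&\le\tau\log(M_1+\Gamma)+\tau\big(E(\Gamma'-\Gamma-H_1)\big).
\end{align*}
Add these, and use $I(M_1)\le I(M)$ and $\|H_1\|\le K/b$. The proposition follows with $H=H_1$, on taking $b$ large and then $\varepsilon$ small.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

\begin{lemma}\label{lem:GT}
For continuous $\phi>0$ and positive $\Gamma'\in\cS$,
\[
\tau\log(\phi(Q)+\Gamma')\ge\int\tau\log(\phi(\lambda)+\Gamma')\,\mu(d\lambda).
\]
\end{lemma}

\begin{proof}
The Golden--Thompson inequality passes from matrices to $\cM$. With \eqref{eq:scalar}, it gives
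\[
\tau\big(e^{-t(\phi(Q)+\Gamma')}\big)\le\tau\big(e^{-t\phi(Q)}e^{-t\Gamma'}\big)=\int\tau\big(e^{-t(\phi(\lambda)+\Gamma')}\big)\,\mu(d\lambda).
\]
Now use $\log z=\int_0^\infty(e^{-t}-e^{-tz})\,dt/t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:reduction}, we must show that $I(Q)=\inf V$ when $3c\le Q\le\lambda_+$. If $\mu$ is a point mass at $\lambda$, both sides equal $\psi(\lambda)$. Assume that it is not.

Let $\gamma_1$ be the bound of Theorem~\ref{thm:structure} for $\|M\|\le\lambda_++1$. Let $[\gamma_-,\gamma_+]\subset(0,\infty)$ be any interval containing $[\gamma_0,\gamma_1]$ in its interior, and let $\gamma_\star$ minimize $V$ on it. Since the interval can be arbitrarily large, it suffices to prove that $I(Q)=V(\gamma_\star)$.

Use \eqref{eq:char} with $M_1=Q$ and $\Gamma=\gamma_\star$. By \eqref{eq:scalar}, $E$ is the scalar $e=g(\gamma_\star)$. So $M_0=r(\gamma_\star)$, and $C_s=c_s(Q)$ with $c_s(\lambda)=(1-s)e+s/(\lambda+\gamma_\star)$. Put
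\[
L_s(\gamma)=\tau\log(M_s+\gamma),\qquad u(s)=I(M_s)-L_s(\gamma_\star)+L(\gamma_\star)-V(\gamma_\star).
\]
The function $u$ is Lipschitz, with $u(0)=0$ and $u(1)=I(Q)-V(\gamma_\star)$. We show that it vanishes.

We need two scalar facts. Let $\gamma\in[\gamma_-,\gamma_+]$ and $d=\gamma-\gamma_\star$. First, $L_s(\gamma)-L_s(\gamma_\star)=\int\log(1+d\,c_s)\,d\mu$. Its $s$-derivative vanishes at $s=0$. Since $\mu$ is not a point mass, its second derivative is at most $-2\beta d^2$ for a constant $\beta>0$. Therefore
\begin{equation}\label{eq:gain}
L_s(\gamma)-L_s(\gamma_\star)\ge L(\gamma)-L(\gamma_\star)+\beta(1-s)(\gamma-\gamma_\star)^2 .
\end{equation}
Second, $\ES(M_s+\gamma)^{-1}=\int c_s/(1+d\,c_s)\,d\mu$. The function $z\mapsto z/(1+dz)$ is concave for $d\ge0$ and convex for $d\le0$. So this integral is at least $g(\gamma_+)$ at $\gamma=\gamma_+$, and at most $g(\gamma_-)$ at $\gamma=\gamma_-$.

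Fix $s<1$ and a small $\eta>0$. Apply Proposition~\ref{prop:lower} to $M_s$, obtaining $H$ and $E'=\ES C(M_s+H)$. We have $\gamma_-\le H+\Gamma(M_s+H)\le\gamma_+$, so the second fact gives $g(\gamma_+)\le E'\le g(\gamma_-)$. We may therefore choose $\Gamma'=g^{-1}(E')$, which has spectrum in $[\gamma_-,\gamma_+]$, and $R=r(\Gamma')$. By Lemma~\ref{lem:GT},
\[
I(M_s)\ge\tau\big[V(\Gamma')+L_s(\Gamma')-L(\Gamma')\big]-\eta,
\]
where the scalar functions act on $\Gamma'$ by functional calculus. By \eqref{eq:gain} and the choice of $\gamma_\star$,
\begin{equation}\label{eq:coercive}
u(s)+\eta\ge\beta(1-s)\,\|\Gamma'-\gamma_\star\|_2^2 .
\end{equation}
In particular $u\ge0$.

For the other direction, write $C(M_s+H)=C_s^\delta$ with $\delta=H+\Gamma(M_s+H)-\gamma_\star$. The supergradient inequality at $M_s+H$ and Lemma~\ref{lem:char} give, for $t>0$,
\[
u(s+t)\le u(s)+Kt\|\delta\|_2^2+K(t^2+\eta),\qquad\|\delta\|_2\le K\|E'-e\|_2\le K\|\Gamma'-\gamma_\star\|_2 .
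\]
Insert \eqref{eq:coercive}, and let $\eta\to0$ and then $t\to0$. We find that $u'(s)\le Ku(s)/(1-s)$ almost everywhere. Since $u(0)=0$, Gronwall's inequality gives $u=0$ on $[0,1)$, and $u(1)=0$ by continuity.

Finally, if $P$ is circularly symmetric, then given $D$ the vector $Dx$ has the law of $x$. This gives the last sentence of the theorem.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{BMDK} J.~Barbier, N.~Macris, M.~Dia, and F.~Krzakala. Mutual information and optimality of approximate message-passing in random linear estimation. \emph{IEEE Trans. Inform. Theory}, 66, 2020.
\bibitem{BMMK} J.~Barbier, N.~Macris, A.~Maillard, and F.~Krzakala. The mutual information in random linear estimation beyond i.i.d.\ matrices. In \emph{ISIT}, 2018. arXiv:1802.08963.
\bibitem{CMX} H.-B. Chen, J.-C. Mourrat, and J.~Xia. Statistical inference of finite-rank tensors. \emph{Ann. H. Lebesgue}, 5, 2022.
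\bibitem{DS} A.~De and R.~Servedio. Efficient deterministic approximate counting for low-degree polynomial threshold functions. In \emph{STOC}, 2014.
\bibitem{DLS} R.~Dudeja, Y.~M. Lu, and S.~Sen. Universality of approximate message passing with semi-random matrices. arXiv:2204.04281, 2022.
\bibitem{DSL} R.~Dudeja, S.~Sen, and Y.~M. Lu. Spectral universality of regularized linear regression with nearly deterministic sensing matrices. arXiv:2208.02753, 2022.
\bibitem{GJKP} N.~Gorini, C.~Jones, D.~Kunisky, and L.~Pesenti. Universality of first-order methods on random and deterministic matrices. arXiv:2604.11729, 2026.
\bibitem{HMP} R.~Herry, D.~Malicet, and G.~Poly. Limit distributions for polynomials with independent and identically distributed entries. Preprint, 2024.
\bibitem{Janson} S.~Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem{LFSW} Y.~Li, Z.~Fan, S.~Sen, and Y.~Wu. Random linear estimation with rotationally-invariant designs: Asymptotics at high temperature. arXiv:2212.10624, 2022.
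\bibitem{LCHZ} L.~Liu, Y.~Chi, S.~Huang, and Z.~Zhang. Random multiplexing. arXiv:2512.24087.
\bibitem{MaPing} J.~Ma and L.~Ping. Orthogonal AMP. \emph{IEEE Access}, 5, 2017.
\bibitem{Mon} A.~Montanari. Estimating random variables from random sparse observations. \emph{Eur. Trans. Telecommun.}, 19, 2008.
\bibitem{MT} A.~Montanari and D.~Tse. Analysis of belief propagation for non-linear problems: The example of CDMA (or: How to prove Tanaka's formula). In \emph{IEEE Information Theory Workshop}, 2006.
\bibitem{NP} D.~Nualart and G.~Peccati. Central limit theorems for sequences of multiple stochastic integrals. \emph{Ann. Probab.}, 33, 2005.
\bibitem{OW} M.~Opper and O.~Winther. Adaptive and self-averaging Thouless--Anderson--Palmer mean-field theory for probabilistic modeling. \emph{Phys. Rev. E}, 64, 2001.
\bibitem{PV} D.~P. Palomar and S.~Verd\'u. Gradient of mutual information in linear vector Gaussian channels. \emph{IEEE Trans. Inform. Theory}, 52, 2006.
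\bibitem{PP} M.~Payar\'o and D.~P. Palomar. Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels. \emph{IEEE Trans. Inform. Theory}, 55, 2009.
\bibitem{PW} Y.~Polyanskiy and Y.~Wu. Wasserstein continuity of entropy and outer bounds for interference channels. \emph{IEEE Trans. Inform. Theory}, 62, 2016.
\bibitem{RP} G.~Reeves and H.~D. Pfister. The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. \emph{IEEE Trans. Inform. Theory}, 65, 2019.
\bibitem{RPRM} G.~Reeves and H.~D. Pfister. Reed--Muller codes on BMS channels achieve vanishing bit-error probability for all rates below capacity. \emph{IEEE Trans. Inform. Theory}, 70, 2024.
\bibitem{RPD} G.~Reeves, H.~D. Pfister, and A.~Dytso. Mutual information as a function of matrix SNR for linear Gaussian channels. In \emph{ISIT}, 2018.
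\bibitem{SS} A.~Sinclair and R.~Smith. \emph{Finite von Neumann Algebras and Masas}. Cambridge University Press, 2008.
\bibitem{TUK} K.~Takeda, S.~Uda, and Y.~Kabashima. Analysis of CDMA systems that are characterized by eigenvalue spectrum. \emph{Europhys. Lett.}, 76, 2006.
\bibitem{Tanaka} T.~Tanaka. A statistical-mechanics approach to large-system analysis of CDMA multiuser detectors. \emph{IEEE Trans. Inform. Theory}, 48, 2002.
\bibitem{TCVS} A.~M. Tulino, G.~Caire, S.~Verd\'u, and S.~Shamai. Support recovery with sparsely sampled free random matrices. \emph{IEEE Trans. Inform. Theory}, 59, 2013.
\bibitem{WZF} T.~Wang, X.~Zhong, and Z.~Fan. Universality of approximate message passing algorithms and tensor networks. \emph{Ann. Appl. Probab.}, 34, 2024.
\bibitem{ZF} R.~Zamir and M.~Feder. A generalization of the entropy power inequality with applications. \emph{IEEE Trans. Inform. Theory}, 39, 1993.
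\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:reduction}}\label{app:reduction}

\begin{proof}
The mutual information depends on $A$ only through $Q$. Replacing $Q$ by $Q+h$ preserves Definition~\ref{def:design} and, by Fact~\ref{fact:MI}, changes the normalized mutual information by at most $h\Var(P)$. By \eqref{eq:th} with $t=1$, the infimum of the potential is also continuous as $h\downarrow0$. So we may assume that $Q\ge3c$.

Write $x_j=\varphi_0(t_j)$ with $t_j$ standard Gaussian and $\varphi_0$ square integrable. In a regular model, let $o=\sqrt\kappa\,u+w'$ be the observation of the second half of $X$, and let $x^{(0)}$ be the first half. Put $D=\operatorname{diag}(o_j/|o_j|)$ and $x^{(1)}=Dx$. Then $(x,D)$ has the law in Assumption~\ref{as:model}. Let
\[
x^{(\theta)}=(1-\theta)x^{(0)}+\theta x^{(1)},\qquad j(\theta)=\MI\big(x^{(\theta)};Ax^{(\theta)}+w\mid o\big).
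\]
We have $j(0)=NI_N(Q)$ and $j(1)=\MI(x;ADx+w\mid D)$. Differentiating the conditional entropy of the output (compare \cite{PW}) gives
\[
j'(\theta)=2\operatorname{Re}\E\big\langle A(x^{(\theta)}-\hat x^{(\theta)}),\,A(x^{(1)}-x^{(0)})\big\rangle,
\]
where $\hat x^{(\theta)}$ is the posterior mean. Hence $|j(1)-j(0)|\le KN(\E|x_1^{(1)}-x_1^{(0)}|^2)^{1/2}$, where $K$ depends only on $\|Q\|$ and second moments. The last factor tends to zero as $\kappa\to\infty$ and $\varphi\to\varphi_0$ in $L^2$. The same bound with $N=1$ shows that $\psi\to\psi_P$ uniformly on bounded sets. Since $r(\gamma)$ is bounded, the potentials converge uniformly. So both sides of Theorem~\ref{thm:main} are limits of their counterparts for regular models, uniformly in $N$.
\end{proof}

\end{document}
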